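# Mixture hazard rates and Dirichlet mixtures: universal posterior consistency

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kernel mixtures driven by a completely random measure are standard priors for hazard rates and, through the Dirichlet process, for densities. Their posterior consistency is known under a Kullback–Leibler condition which, for any prior, only a meagre set of densities satisfies. We remove this condition. For Dirichlet mixtures of unimodal or radial kernels, with an arbitrary base measure, the posterior is $L^1$-consistent at every density in the support of the prior. In particular, the Dirichlet location–scale mixture of normals is $L^1$-consistent at every density, and weakly consistent at every probability distribution for which the posterior is defined. The $L^1$ statement extends to full covariance matrices with the usual Wishart base measures. We prove the corresponding theorem for mixture hazards under arbitrary independent censoring. By contrast, the usual normal mixture with a common bandwidth is inconsistent at the Cauchy distribution.

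**Keywords:** Bayesian nonparametrics; Completely random measure; Dirichlet mixture; Posterior consistency; Random hazard rate; Survival analysis.

**AMS classifications:** 62G20; 62G07; 62N02; 60G57.

## 1. Introduction

Much of Bayesian nonparametric practice rests on random functions of the form

$$\tilde h(t)=\int_{\mathbb X}k(t,x)\,\tilde\mu(dx),\tag{1}$$

where $k$ is a kernel and $\tilde\mu$ is a completely random measure (CRM). Dykstra and Laud (1981) and Lo and Weng (1989) used (1) as a hazard rate, and James (2005) described the posterior for a general CRM. Normalizing (1) with a gamma CRM gives the Dirichlet mixtures of Ferguson (1983) and Lo (1984).

Peccati and Prünster (2008) studied how $k$ and $\tilde\mu$ shape the prior, through central limit theorems for functionals of (1) over long horizons. De Blasi, Peccati and Prünster (2009) found that, in the standard examples, these limits survive conditioning on any fixed sample. The tails of the model thus remain those of the prior, however badly they match the data. This raises the question whether such a mismatch, or any other irregularity of the truth, can prevent the posterior from converging to it.

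The available answers go through the theorem of Schwartz (1965), which requires the prior to charge every Kullback–Leibler neighbourhood of the true density $f_0$. For hazards, Drăghici and Ramamoorthi (2003) treated the Dykstra–Laud kernel. De Blasi, Peccati and Prünster (2009) proved weak consistency for four kernels. They assume moments of $f_0$ matched to the growth of the prior cumulative hazard, regularity of the true hazard, and a censoring density with full support. Del Sole, Lijoi and Prünster (2026) rely on the same moment conditions, and Donnet et al. (2017) give rates under prior mass conditions.

For densities, the main results are due to Ghosal, Ghosh and Ramamoorthi (1999), Lijoi, Prünster and Walker (2005), Tokdar (2006), Wu and Ghosal (2008, 2010) and Canale and De Blasi (2017). They impose entropy or moment conditions on $f_0$ and, for $L^1$-consistency, tail conditions on the prior.

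Kernel density estimators, in contrast, are $L^1$-consistent at every density (Devroye, 1983). Tail-free priors are weakly consistent throughout their support (Freedman, 1963; Fabius, 1964). But mixtures such as (1) are not tail-free in general, and natural modifications of the Dirichlet process can be inconsistent (Diaconis and Freedman, 1986). To our knowledge, none of the usual mixture priors was known to be consistent at every density.

We prove that the Dirichlet location–scale mixture of normals has this property, and that so do suitable mixture hazards. Both facts follow from a theorem whose only assumption on the truth is that it can be approximated by finite mixtures in a weighted $L^1$ norm.

The proof sets aside the small fraction of observations at which the approximation is poor, and absorbs them into the prior. Their marginal likelihood can be arbitrarily small or large, but it cancels from Bayes' formula. The reason is that $m$ observations, wherever they lie, create at most $m$ atoms, and these atoms can be shrunk at a cost $C^m$ which does not depend on their positions.

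Several earlier ideas are related. Pfanzagl (1988) used convexity to remove integrability conditions for maximum likelihood in mixtures, and Kleijn (2021) developed general substitutes for Schwartz's condition. Our testing step follows Schwartz (1965) and Barron, Schervish and Wasserman (1999). Tests based on order $n$ cells are due to Barron (1989), and sieves of mixtures with few atoms appear in Shen, Tokdar and Ghosal (2013).

Section 2 fixes the setting and Section 3 states the main results. Section 4 treats specific kernels. The proofs are in Section 5, and Section 6 lists open questions.

## 2. Basic concepts and notations

Let $\mathbb X$ be a Polish space and $\tilde N$ a Poisson random measure on $(0,\infty)\times\mathbb X$ with $\sigma$-finite intensity $\nu(dv,dx)=\rho(dv|x)\lambda(dx)$. Put $\tilde\mu(dx)=\int v\,\tilde N(dv,dx)$, and let $\Pi$ be its law. Each $\rho(\cdot|x)$ is nonzero and finite on compact subsets of $(0,\infty)$. We assume that, for some $D\ge1$,

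$$\rho([v,2v)\,|\,x)\le D\,\rho([v/2,v)\,|\,x)\qquad\text{for all }v>0,\ x\in\mathbb X.\tag{H1}$$

This holds for the following CRMs.

1. *Generalized and extended gamma:* $\rho(dv|x)\propto v^{-1-\vartheta}e^{-\gamma(x)v}dv$ with $\vartheta<1$. The substitution $v\mapsto2v$ gives $D=\max(1,2^{-\vartheta})$. Stable CRMs and compound Poisson CRMs with gamma jumps are included.
2. *Beta:* $\rho(dv|x)=c(x)v^{-1}(1-v)^{c(x)-1}dv$ on $(0,1)$, with $\inf c>0$. The same substitution works where $c(x)\ge1$. Where $c(x)<1$, both masses in (H1) are at most $4$, and for $v<1$ the one on the right is at least $c(x)\log2$.

The kernel $k\ge0$ is jointly measurable, and we write $k_x=k(\cdot,x)$. We assume:

**(H2)** For every $x$, the function $k(t,\cdot)$ is lower semicontinuous at $x$ for Lebesgue-almost every $t$.

The results in $L^1$ use one more condition.

**(H3)** For some $J$, each $k_x$ is a sum of at most $J$ nonnegative functions $u$ whose level sets $\{u>c\}$, $c>0$, are intervals (in dimension one) or Euclidean balls (in higher dimension).

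### 2.1 The two sampling models

Write $\langle g,w\rangle=\int g(t)w(t)\,dt$. A realization of $(\tilde\mu,\tilde h)$ is denoted by $(\mu,h)$.

**(S) Survival model.** Here $t\in(0,\infty)$, $H(t)=\int_0^th$ and $f=he^{-H}$. We assume that $\tilde H(t)<\infty$ a.s. for each $t$. The lifetimes $U_i$ are i.i.d. with density $f_0$, hazard $h_0$ and cumulative hazard $H_0$. The censoring times $C_i$ are i.i.d. with any law on $(0,\infty]$, and independent of the lifetimes. We observe $Z_i=U_i\wedge C_i$ and $\Delta_i=\mathbb I(U_i\le C_i)$, and we put

$$y(t)=\mathbb P(Z_1\ge t),\qquad y_n(t)=\frac1n\sum_{i\le n}\mathbb I(Z_i\ge t).$$

A *window* is an interval $(0,\tau]$ with $y(\tau)>0$.

**(D) Density model.** Here $t\in\mathbb R^d$ and each $k_x$ is a probability density. The prior is the law of $\int k_x\,\tilde P(dx)$, where $\tilde P$ is a Dirichlet process with finite base measure $\alpha$. The $Z_i$ are i.i.d. with density $f_0$. Take $\lambda=\alpha$ and $\rho(dv|x)=v^{-1}e^{-v}dv$, so that $\tilde P=\tilde\mu/\tilde\mu(\mathbb X)$ and $f=h/\mu(\mathbb X)$. Put $h_0=f_0$, $\Delta_i=1$ and $y=y_n=1$. The only *window* is $\mathbb R^d$.

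In both models we study the probability measure

$$\Pi_n(d\mu)\ \propto\ \prod_{i\le n:\,\Delta_i=1}h(Z_i)\;e^{-n\langle h,y_n\rangle}\,\Pi(d\mu).\tag{2}$$

In (S) this is the posterior. In (D), $\tilde P$ is independent of $\tilde\mu(\mathbb X)$. Hence the law of $f$ under (2) is exactly the Dirichlet mixture posterior, while $\mu(\mathbb X)$ is gamma with shape $\alpha(\mathbb X)+n$ and rate $n+1$.

### 2.2 Further notation

The uncensored observations have sub-density $h_0y$. We assume that $p=\langle h_0,y\rangle=\mathbb P(\Delta_1=1)$ is positive.

Let $\mathbb X_0$ be the set of points of $\operatorname{supp}\lambda$ at which $x\mapsto\langle k_x,y\rangle$ is finite and continuous. Define

$$\mathscr C=\text{the closed convex cone in }L^1(y\,dt)\text{ generated by }\{k_x:x\in\mathbb X_0\}.$$

In (D), a density lies in $\mathscr C$ exactly when it is an $L^1$-limit of finite mixtures of the $k_x$, $x\in\operatorname{supp}\alpha$.

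A sequence of sets $\mathcal U_n$ of measures is *negligible* if there is $c>0$ such that, almost surely, $\Pi_n(\mathcal U_n)\le e^{-cn}$ for all large $n$. Measures are completed where needed, so that analytic sets are measurable.

## 3. Main results: consistency without a Kullback–Leibler condition

The first theorem concerns linear functionals and puts no restriction on the shape of the kernel.

**Theorem 1.** *In model (S) or (D), assume (H1), (H2) and $h_0\in\mathscr C$. Then (2) is almost surely well defined. Let $W_0$ be a window, $\varepsilon\in(0,1)$ and $\beta=p\varepsilon^2/1000$. For any deterministic families $\mathfrak B_n$ of at most $e^{\beta n}$ Borel subsets of $W_0$, the sets*

$$\Big\{\max_{B\in\mathfrak B_n}\Big|\int_B(h-h_0)\,y\,dt\Big|>\varepsilon\Big\}\tag{3}$$

*are negligible. In particular, $\{|\int_{W_0}\varphi\,(h-h_0)|>\varepsilon\}$ is negligible for every bounded Borel $\varphi$, and in (S) so is $\{\sup_{W_0}|H-H_0|>\varepsilon\}$.*

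**Theorem 2.** *Assume in addition (H3). Then $\{\int_{W_0}|h-h_0|>\varepsilon\}$ is negligible for every window $W_0$ and every $\varepsilon>0$. Moreover,*

$$\{\|f-f_0\|_1>\varepsilon\}\ \text{ is negligible for every }\varepsilon>0\tag{4}$$

*in model (D), and also in model (S) provided $y(t)>0$ whenever $\mathbb P(U_1>t)>0$.*

No moment or tail condition is imposed on $f_0$ or on the base measure. In (D) the prior is carried by the closed set $\mathscr C$, so $f_0\in\mathscr C$ is necessary as well as sufficient for (4).

For normal kernels we obtain the following. Let $\mathbb P_n$ be the empirical measure and $K^\varepsilon$ the open $\varepsilon$-neighbourhood of a set $K$.

**Theorem 3.** *Consider model (D) with normal kernels on $\mathbb R^d$, $d\ge1$.*

(A) *Let $k_x$ be the $\mathscr N(\xi,\sigma^2I)$ density, $x=(\xi,\sigma)$, and let $\alpha$ be any base measure with full support. Then (4) holds for every density $f_0$.*

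(B) *Let $k_x$ be the $\mathscr N(\xi,\Omega^{-1})$ density, $x=(\xi,\Omega)$. Under $\alpha/\alpha(\mathbb X)$, let $\Omega$ be nonsingular Wishart. Let $\xi$ either be independent of $\Omega$ with any law of full support, or be $\mathscr N(\xi_0,c_0\Omega^{-1})$ given $\Omega$, with $c_0>0$. Then (4) holds for every density $f_0$.*

(C) *In the setting of* (A), *for each compact $K$ and $\varepsilon>0$ there are $C,c>0$ such that*

$$\Pi_n\Big\{\int_{K^\varepsilon}f<\mathbb P_n(K)-\varepsilon\Big\}\le Ce^{-cn}\tag{5}$$

*for every $n$ and every data set with finite marginal likelihood. Hence the posterior is almost surely weakly consistent at every probability distribution under which it is defined.*

The marginal likelihood in (C) is finite for all data when $1/\sigma$ has all moments under $\alpha$, as with inverse gamma variances. Part (C) then covers discrete and singular distributions.

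**Remark.** No verification of Schwartz's condition could give (A) or (B). Take any prior on densities, with mean $\bar f$, and suppose that it gives mass $a>0$ to $\{f:\mathrm{KL}(f_0,f)<1\}$. By convexity, $\mathrm{KL}(f_0,\bar f)\le1+\log(1/a)$. Each set $\{g:\mathrm{KL}(g,\bar f)\le j\}$ is closed in $L^1$. It has empty interior in the space of densities, as one sees by mixing in a narrow spike. The Kullback–Leibler support of every prior is therefore meagre.

## 4. Applications

### 4.1 Mixture hazards

Let $\lambda$ have full support and let the CRM satisfy (H1). The kernels below satisfy (H2), and (H3) with $J=1$. Since $\langle h_0,y\rangle\le1$, dominated convergence shows that $h_0\in\mathscr C$ whenever $h_0$ is an almost everywhere limit from below of finite mixtures over $\mathbb X_0$.

*(i) Dykstra–Laud kernel,* $k(t,x)=\mathbb I(x\le t)$. Theorem 2 applies to every nondecreasing hazard. Such a lifetime has a finite mean, so $\mathbb X_0=[0,\infty)$, and $h_0$ is a limit from below of nondecreasing step functions.

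*(ii) Ornstein–Uhlenbeck kernel,* $k(t,x)\propto e^{-\varkappa(t-x)}\mathbb I(x\le t)$. Again $\mathbb X_0=[0,\infty)$. Theorem 2 applies whenever $e^{\varkappa t}h_0(t)$ is nondecreasing.

In (i) and (ii) every draw from the prior has the stated monotonicity, so these classes cannot be enlarged on $\{y>0\}$.

*(iii) Exponential kernel,* $k(t,x)=x^{-1}e^{-t/x}$. Theorem 2 applies to every completely monotone hazard: truncate Bernstein's representation and round the exponents upwards. This includes Weibull hazards that are unbounded at the origin and Pareto lifetimes with infinite mean. Both are excluded in De Blasi, Peccati and Prünster (2009).

*(iv) Rectangular kernel with one bandwidth per atom,* $k(t,(u,b))=\mathbb I(|t-u|\le b)$. Now $\mathscr C$ is the whole positive cone of $L^1(y\,dt)$. The posterior is therefore $L^1$-consistent on every window, for every lifetime density and every censoring distribution.

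### 4.2 Density mixtures and the role of the bandwidth

Theorem 2 gives consistency at every density for location–scale mixtures of any radially nonincreasing kernel, provided $\alpha$ has full support. Likewise, gamma or lognormal mixtures over both parameters are consistent at every density on $(0,\infty)$.

It matters that each atom carries its own bandwidth. A parameter shared by all the atoms can be controlled by a single observation.

**Theorem 4.** *Let $\tilde f(t)=\int\sigma^{-1}\phi((t-\xi)/\sigma)\,\tilde P(d\xi)$, where $\phi$ is the standard normal density and $\tilde P$ is a Dirichlet process with base measure proportional to $\mathscr N(0,1)$. Let $\sigma$ be independent of $\tilde P$, with any prior of full support on $(0,\infty)$. For i.i.d. Cauchy data and every $s>0$, the posterior probability of $\{\sigma\le s\}$ tends to zero in probability. Consequently, the posterior law of $\|f-f_0\|_1$ concentrates at $2$.*

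## 5. Proofs and further techniques

### 5.1 Conditioning on arbitrary points

Fix points $t_1,\dots,t_m$. For a function $w\ge0$ with $\langle\tilde h,w\rangle<\infty$ a.s., put

$$M(w)=\mathbb E\Big[e^{-\langle\tilde h,w\rangle}\prod_{i\le m}\tilde h(t_i)\Big],\qquad \Psi(w)=\int\big(1-e^{-v\langle k_x,w\rangle}\big)\,d\nu .$$

When $0<M(w)<\infty$, let $\Pi^w$ be the probability measure proportional to $e^{-\langle h,w\rangle}\prod_ih(t_i)\,\Pi(d\mu)$. We use the following representation, due to James (2005).

**Lemma 1.** *We have $M(w)=e^{-\Psi(w)}\sum_{\mathcal P}\prod_{S\in\mathcal P}I_S(w)$, where $\mathcal P$ ranges over the partitions of $\{1,\dots,m\}$ and*

$$I_S(w)=\int v^{|S|}e^{-v\langle k_x,w\rangle}\prod_{i\in S}k(t_i,x)\,\nu(dv,dx).$$

*Under $\Pi^w$, the measure $\mu$ is the sum of a CRM with intensity $e^{-v\langle k_x,w\rangle}\nu$ and an independent measure $\sum_{S\in\mathcal P}v_S\delta_{x_S}$. Given the random partition $\mathcal P$, the pairs $(v_S,x_S)$ are independent, with laws proportional to the integrands of the $I_S(w)$.*

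Indeed, the factor $e^{-\langle h,w\rangle}$ tilts the Poisson intensity. One then expands the product and applies the multivariate Mecke formula (Last and Penrose, 2017, Theorem 4.4), which holds for every $\sigma$-finite $\nu$.

The next estimate is the basis of the paper. Its constant does not depend on $t_1,\dots,t_m$.

**Lemma 2.** *Assume (H1). If $w\le w'\le2^jw$ for an integer $j\ge0$, then*

$$M(w)\le e^{\Psi(w'-w)}\,D_j^{\,m}\,M(w'),\qquad D_j=2^{j+2}D^{j+1}.$$

*Proof.* Fix $x$ and put $s=\langle k_x,w\rangle$ and $s'=\langle k_x,w'\rangle\le2^js$. For a dyadic interval $I=[u,2u)$, let $I'=2^{-j-1}I$. By (H1), $\rho(I|x)\le D^{j+1}\rho(I'|x)$. For $v\in I'$ we have $2u\le2^{j+2}v$ and $s'v\le su$. Hence, for $l\ge1$,

$$\int_Iv^le^{-sv}\rho(dv|x)\le(2u)^le^{-su}D^{j+1}\rho(I'|x)\le D_j^{\,l}\int_{I'}v^le^{-s'v}\rho(dv|x).$$

Summing over $I$ and integrating in $x$ gives $I_S(w)\le D_j^{|S|}I_S(w')$. Also $\Psi(w')\le\Psi(w)+\Psi(w'-w)$. Now apply Lemma 1. ∎

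For $z=((v_1,x_1),\dots,(v_l,x_l))$, write $g_z=\sum_jv_jk_{x_j}$.

**Lemma 3.** *Assume (H1), (H2) and $h_0\in\mathscr C$, and let $\eta\in(0,1)$. There are a Borel set $A\subset\{h_0>0\}$, contained in a window, and sets $V_1,\dots,V_l$ with $0<\nu(V_j)<\infty$, such that $\int_{A^c}h_0y<\eta$ and*

$$g_z\ge(1-\eta)h_0\ \text{ on }A,\qquad\langle g_z,y\rangle\le p+\eta\qquad\text{for all }z\in V=V_1\times\dots\times V_l.$$

*Proof.* Choose a finite sum $\sum_ia_ik_{x_i}$, with $x_i\in\mathbb X_0$, within $\eta^2/4$ of $h_0$ in $L^1(y\,dt)$. Let $O_i$ be a ball around $x_i$. As it shrinks, $\inf_{x\in O_i}k_x$ increases a.e. to $k_{x_i}$ by (H2), and $\sup_{x\in O_i}\langle k_x,y\rangle$ tends to $\langle k_{x_i},y\rangle$.

By (H1), $\nu((0,\epsilon)\times O_i)>0$ for every $\epsilon>0$. So there are arbitrarily small $v_i>0$ such that $\nu(I_i\times O_i)>0$ for every open interval $I_i\ni v_i$. Include among the $V_j$ exactly $\lceil a_i/v_i\rceil$ copies of a subset of $I_i\times O_i$ with finite positive measure.

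Take $O_i$, then $v_i$, then $I_i$ small enough. Every $g_z$ then satisfies $\langle g_z,y\rangle\le p+\eta$, and all of them dominate one Borel function $g$ with $\langle|g-h_0|,y\rangle<\eta^2/2$. The set $\{g<(1-\eta)h_0\}$ has $h_0y$-measure less than $\eta/2$. Let $A$ be the intersection of its complement with $\{h_0>0\}$ and with a window of $h_0y$-measure greater than $p-\eta/2$. ∎

**The posterior is well defined.** Let $t_1,\dots,t_m$ be any subset of the uncensored observations. We check that $0<M(ny_n)<\infty$ almost surely.

In (S), $M(ny_n)\le\mathbb E\prod_i\tilde h(t_i)e^{-\tilde H(t_i)}$, which is Lebesgue integrable in $(t_1,\dots,t_m)$. In (D), $M(n)$ is itself integrable. This gives finiteness.

For positivity, let $E$ be the set of $t$ such that $k(t,\cdot)=0$ $\lambda$-a.e. By (H2), every $k_x$ with $x\in\mathbb X_0$ vanishes a.e. on $E$. Hence so does $h_0y$, and no $t_i$ lies in $E$. The partition into singletons then contributes a positive term in Lemma 1.

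### 5.2 A comparison inequality

Let $A\subset\{h_0>0\}$ be a subset of a window $W$ with $p_A=\int_Ah_0y>0$. Call an uncensored observation *regular* if it lies in $A$ and *irregular* otherwise. Let $n'$ and $m$ be their respective numbers.

Let $\mathscr F_n$ be generated by the set of regular indices and by all the other observations among the first $n$. Given $\mathscr F_n$, the regular observations are i.i.d. with density $q=h_0y\,\mathbb I_A/p_A$. Put

$$s=s(h)=\int_Why,\qquad q_h=\frac{hy\,\mathbb I_W}{s},\qquad R_n(h)=\prod_{i\ \mathrm{regular}}\frac{q_h(Z_i)}{q(Z_i)}.$$

If $s=0$, set $q_h=q$. Such $h$ vanish a.e. on $W$, so by Fubini's theorem they almost surely contribute nothing to the posterior once $n'\ge1$.

**Proposition 1.** *Assume (H1), (H2) and $h_0\in\mathscr C$. Let $W_0$ be a window and $0<\kappa<p/2$. There are a window $W\supset W_0$, a set $A\subset W$ with $p_A>p-\kappa$, and $\mathscr F_n$-measurable probability measures $\Pi_n'$, such that almost surely, for all large $n$:*

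(a) *$\Pi_n'$ is a measure $\Pi^w$ as in Lemma 1, built on $m\le\kappa n$ points, with $w$ constant in model (D);*

(b) *for every measurable set $\mathcal U$,*

$$\Pi_n(\mathcal U)\le e^{\kappa n}\int_{\mathcal U}e^{-n(\sqrt s-\sqrt p)^2/2}\,R_n(h)\,\Pi_n'(d\mu).\tag{6}$$

*Proof.* We first choose the constants. Since $\log r\le2(\sqrt r-1)$, maximizing a quadratic in $\sqrt s$ gives, for $s,p'>0$ and $0<a\le1/8$,

$$p'\log\frac s{p'}-(1-2a)s+p+\frac{(\sqrt s-\sqrt p)^2}2\le\frac{(2\sqrt{p'}-\sqrt p)^2}{2-8a}+\frac{3p}2-2p'.\tag{7}$$

The right side tends to $0$ as $a\to0$ and $p'\to p$. Fix $a=2^{-j}$ and $\eta_1>0$ such that it is at most $\kappa/2$ whenever $|p'-p|\le\eta_1$. Then choose $\eta<\min(\eta_1,\kappa)$ with

$$\eta\log D_{j+1}-\log(1-\eta)+\eta<\kappa/4.\tag{8}$$

Take $A$ and $V$ from Lemma 3, and a window $W\supset A\cup W_0$. Almost surely, $n'/n\to p_A\in(p-\eta,p]$, and eventually $m\le\eta n$.

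Let $t_1,\dots,t_m$ be the irregular observations, and put

$$w=n\,(a\,y\,\mathbb I_W+y_n\mathbb I_{W^c}),\qquad w'=ny_n .$$

Off $W$, the function $y_n$ depends only on observations outside $W$. Thus $w$ is $\mathscr F_n$-measurable. Define $\Pi_n'=\Pi^w$ if $0<M(w)<\infty$, and $\Pi'_n=\Pi$ otherwise.

By the Glivenko–Cantelli theorem, eventually $|y_n-y|\le ay$ on $W$. Then

$$w\le w'\le2^{j+1}w,\qquad n(1-2a)\,y\,\mathbb I_W\le w'-w\le n\,\mathbb I_W .$$

Since $\int_W\tilde h<\infty$ a.s., we have $\int(1\wedge v\langle k_x,\mathbb I_W\rangle)\,d\nu<\infty$. Dominated convergence gives $\Psi(n\mathbb I_W)=o(n)$. Lemma 2 therefore yields

$$1\le M(w)/M(w')\le D_{j+1}^{\,\eta n}\,e^{o(n)}.\tag{9}$$

In particular, (a) holds. With products taken over the regular observations, (2) reads

$$\Pi_n(\mathcal U)=\frac{M(w)}{M(w')}\cdot\frac{\int_{\mathcal U}e^{-\langle h,w'-w\rangle}\prod h(Z_i)\,d\Pi^w}{\int\prod h(Z_i)\,d\Pi^{w'}}.\tag{10}$$

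To bound the denominator, keep only the CRM part in Lemma 1, and restrict to the event that it has exactly $l$ Poisson points in $\bigcup_jV_j$. This gives

$$\int\prod h(Z_i)\,d\Pi^{w'}\ge\frac{e^{-\nu(\bigcup V_j)}}{l!}\int_Ve^{-n\langle g_z,y_n\rangle}\prod g_z(Z_i)\,\nu^{\otimes l}(dz).$$

Let $\bar g$ be the average of $g_z$ over $V$. By the strong law of large numbers, $\langle\bar g,y_n\rangle\to\langle\bar g,y\rangle\le p+\eta$. By Lemma 3 and Jensen's inequality, the denominator is at least

$$(1-\eta)^n\,e^{-n(p+\eta)-o(n)}\prod h_0(Z_i).\tag{11}$$

On $A$ we have $h/h_0=(s/p_A)\,q_h/q$. Combining (8)–(11),

$$\Pi_n(\mathcal U)\le e^{\kappa n/4+o(n)}\int_{\mathcal U}(s/p_A)^{n'}e^{np-n(1-2a)s}R_n(h)\,d\Pi_n'.$$

Replacing $p_A$ by $p'=n'/n$ costs a factor $e^{o(n)}$, and (7) now gives (6). ∎

Note that $\mathbb E[R_n(h)|\mathscr F_n]\le1$. For deterministic sets $\mathcal U_n$, the conditional Markov inequality and the Borel–Cantelli lemma show that, almost surely, eventually

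$$\int_{\mathcal U_n}R_n\,d\Pi_n'\le e^{\kappa n}\,\Pi_n'(\mathcal U_n).\tag{12}$$

Together with (6), this gives the following criterion:

$$\text{if a.s. }\Pi_n'(\mathcal U_n)\le e^{-3\kappa n}\text{ eventually, then }\mathcal U_n\text{ is negligible.}\tag{13}$$

### 5.3 Proof of Theorem 1

Apply Proposition 1 with $\kappa=\beta$. On $\mathcal U=\{|s-p|>\varepsilon/4\}$ we have $|\sqrt s-\sqrt p|\ge\varepsilon/12$. By (6) and (12), eventually $\Pi_n(\mathcal U)\le\exp\{n(2\beta-\varepsilon^2/288)\}$. Thus $\mathcal U$ is negligible.

Let $\mathcal U_n$ be the part of (3) outside $\mathcal U$. For $B\subset W_0$ we have $\int_Bhy=s\int_Bq_h$ and $|\int_Bh_0y-p\int_Bq|\le2\kappa\le\varepsilon/4$. So for each $\mu\in\mathcal U_n$ there is $B\in\mathfrak B_n$ with $|\int_B(q_h-q)|>\varepsilon/2$.

Let $G_n$ be the event that, for all $B\in\mathfrak B_n$, the proportion of regular observations in $B$ is within $\varepsilon/4$ of $\int_Bq$. The $\mathscr F_n$-measurable event $\{n'\ge pn/2\}$ holds eventually. On it, Hoeffding's inequality gives

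$$\mathbb P(G_n^c\,|\,\mathscr F_n)\le2e^{\beta n-p\varepsilon^2n/16}.$$

Hence $G_n$ holds eventually.

For $\mu\in\mathcal U_n$, the quantity $\mathbb E[\mathbb I_{G_n}R_n(h)|\mathscr F_n]$ is at most the probability of $G_n$ for a sample of size $n'$ from $q_h$. By Hoeffding's inequality again, this is at most $2e^{-p\varepsilon^2n/16}$ on $\{n'\ge pn/2\}$. Integrate against $\Pi_n'$, argue as for (12), and use (6). Eventually

$$\Pi_n(\mathcal U_n)\le2\exp\{n(2\beta-p\varepsilon^2/16)\},$$

which proves the first claim. The bound on $|\mathfrak B_n|$ is needed only for large $n$.

If $\varphi$ is bounded, then $\varphi/y$ is a uniform limit of simple functions on $W_0$, and $\int_{W_0}hy\le2$ outside a negligible set. This proves the claim on linear functionals. The claim on $H$ follows because $H$ is monotone and $H_0$ is continuous. ∎

### 5.4 Proof of Theorem 2

We first show that the posterior uses few atoms.

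**Lemma 4.** *Under the assumptions of Theorem 1, fix $\delta,\varepsilon>0$. Let $\mathcal S_n$ be the set of $\mu$ that are a sum of at most $\delta n$ atoms and of a measure $\mu'$ with $\int\langle k_x,\mathbb I_{W_0}\rangle\,\mu'(dx)\le\varepsilon$. Then $\mathcal S_n^c$ is negligible.*

*Proof.* Apply Proposition 1 with $\kappa<\min(\delta/2,p/3)$. Under $\Pi_n'$, the measure $\mu$ consists of at most $\delta n/2$ atoms plus a CRM with intensity at most $\nu$.

Put $b(v,x)=v\langle k_x,\mathbb I_{W_0}\rangle$ and $L=2/\varepsilon$. As above, $\int(1\wedge Lnb)\,d\nu=o(n)$. The number of Poisson points with $Lnb>1$ therefore has mean $o(n)$. For large $n$, it exceeds $\delta n/2$ with probability at most $e^{-2n}$.

The sum $Y$ of $b$ over the remaining points satisfies

$$\mathbb E\,e^{LnY}\le\exp\Big\{2\int(1\wedge Lnb)\,d\nu\Big\}=e^{o(n)}.$$

So $Y>\varepsilon$ has probability at most $e^{-2n+o(n)}$. Thus $\Pi_n'(\mathcal S_n^c)\le e^{-n}$ eventually, and (13) applies. ∎

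Fix $\varepsilon\in(0,1)$ and the corresponding $\beta$. In (S), let $Q=W_0$. In (D), let $Q$ be a cube with $\int_{Q^c}f_0<\varepsilon$. Divide $Q$ into $\lfloor(\beta n)^{1/d}\rfloor^d$ congruent cells of side $\ell$, where $d=1$ in (S).

Let $\|\cdot\|$ be the norm of $L^1(Q,y\,dt)$, and let $T_n$ average a function over each cell with respect to $y\,dt$. The operator $T_n$ is a contraction. Approximation by continuous functions shows that $\|T_nh_0-h_0\|\to0$.

Apply Theorem 1 to the family consisting of $W_0\setminus Q$ and of all unions of cells. Outside a negligible set, $|\int_B(h-h_0)y|\le\varepsilon$ for all these $B$. Consequently,

$$\|T_n(h-h_0)\|\le2\varepsilon,\qquad\int_{W_0\setminus Q}hy\le2\varepsilon,\qquad\int_{W_0}h\le C_0:=\frac3{\inf_{W_0}y}.\tag{14}$$

Suppose also that $\mu\in\mathcal S_n$, with $\delta$ to be chosen. By (H3), on $W_0$,

$$h=\sum_{i\le J\delta n}\int_0^\infty\mathbb I\{u_i>c\}\,dc+h_3,\qquad\|h_3\|\le\varepsilon,$$

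where the level sets, intersected with $W_0$, are bounded intervals or balls. Fix $\Lambda\ge1$. Split the sum as $h_1+h_2$, where $h_1$ collects the level sets of diameter at least $\Lambda\ell$ and $h_2$ collects the others.

*Large level sets.* For such a set $B$, the function $\mathbb I_B-T_n\mathbb I_B$ vanishes off the cells that meet $\partial B$. These cells have total volume at most $c_d|B|/\Lambda$. Hence $\|h_1-T_nh_1\|\le c_dC_0/\Lambda$. Choose $\Lambda$ to make this at most $\varepsilon$.

*Small level sets.* Those of a given $u_i$ are nested, so together they meet at most $(\Lambda+2)^d$ cells. Thus, on $Q$, the function $h_2$ vanishes off a union $E$ of cells with

$$|E|\le J\delta n(\Lambda+2)^d\ell^d\le2J\delta(\Lambda+2)^d|Q|/\beta$$

for large $n$. Choose $\delta$ so small that this bound forces $\int_Eh_0y\le\varepsilon$. Since $E$ belongs to our family, $\|h_2\|\le\int_Ehy\le2\varepsilon$.

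For large $n$ we obtain

$$\|h-h_0\|\le\|h_1-T_nh_1\|+2\|h_2\|+2\|h_3\|+\|T_n(h-h_0)\|+\|T_nh_0-h_0\|\le10\varepsilon .$$

By (14) and Lemma 4, $\int_{W_0}|h-h_0|\,y\le13\varepsilon$ outside a negligible set. This proves the first claim.

In (D), (4) follows from $\|f-f_0\|_1\le2\|h-f_0\|_1$. In (S), it follows from

$$\|f-f_0\|_1\le(2+H_0(\tau))\int_0^\tau|h-h_0|+2e^{-H_0(\tau)},$$

because the assumption on $y$ provides windows with $H_0(\tau)$ arbitrarily large. ∎

### 5.5 Proof of Theorem 3

**Part (A).** Every density is an $L^1$-limit of finite mixtures of spherical normals, so Theorem 2 applies.

**Part (B).** Again $f_0\in\mathscr C$, so Theorem 1 and Proposition 1 apply. Condition (H3) fails when $d\ge2$, and we use a covering argument instead.

Put $\omega(x)=e+\operatorname{tr}\Omega$. Let the Wishart law have $r$ degrees of freedom and scale matrix $\Sigma_0$. Under the law proportional to $\prod_{i\in S}k(t_i,x)\,\alpha(dx)$, the matrix $\Omega$ given $\xi$ is Wishart. It has at most $r+|S|+1$ degrees of freedom and scale matrix at most $\Sigma_0$. The mean of $\omega$ is therefore at most $C_1^{|S|}$, with $C_1$ independent of the points.

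Fix $\varepsilon\in(0,1)$ and $\delta>0$. Let $\mathcal S_n'$ be the set of measures

$$\mu=\sum_{j\le l}v_j\delta_{x_j}+\mu',\qquad\mu'(\mathbb X)\le\varepsilon,\qquad\sum_{j\le l}\log\omega(x_j)\le\delta n.$$

Under $\Pi_n'$, take as the $x_j$ the atoms singled out in the proof of Lemma 4. Since $w$ is constant, Lemma 1 gives

$$\int\prod_j\omega(x_j)\,d\Pi_n'\le C_1^{\,m}\exp\Big\{\int_{\{Lnv>1\}}\omega\,d\nu\Big\}\le C_1^{\,\kappa n}e^{O(\log n)}.$$

By Markov's inequality and the bound on $Y$ in that proof, $\Pi_n'(\mathcal S_n'^{\,c})\le e^{-3\kappa n}$ eventually, provided $\kappa$ is small enough. By (13), $\mathcal S_n'^{\,c}$ is negligible.

Let $Q$ be a cube with $\int_{Q^c}f_0<\varepsilon$. If $\int_Qk_x>\varepsilon$, then $\Omega^{-1}$ and $\xi$ are bounded in terms of $Q$ and $\varepsilon$. The first bound follows by projecting on the leading eigenvector of $\Omega^{-1}$, and the second then follows from Chebyshev's inequality.

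On $\{\Omega^{-1}\ge I/u\}$, with $u\ge e$, the map $(\xi,\Omega^{-1})\mapsto k_x\in L^1$ has Lipschitz constant $O(u)$. Hence $\{k_x:\omega(x)\le u\}$ has an $\varepsilon$-net in $L^1(Q)$ with at most $u^{C_2}$ elements, consisting of $0$ and of normal densities.

Consider now the functions $h$ with $\mu\in\mathcal S_n'$ and $\mu(\mathbb X)\le3$. To approximate them, we make three choices.

- The sequence $(\lceil\log\omega(x_j)\rceil)_{j\le l}$ has sum at most $2\delta n$, so there are at most $4^{\delta n}$ possibilities.
- Given that sequence, there are at most $e^{2C_2\delta n}$ choices of net points for the kernels.
- Since $l\le\delta n$, the weights have an $\varepsilon$-net in $\ell^1$ with at most $(1+6/\varepsilon)^{\delta n}$ points.

These functions therefore have a $5\varepsilon$-net in $L^1(Q)$ of size at most $e^{C_3\delta n}$, with $C_3$ independent of $\delta$. Choose $\delta<\beta/(2C_3)$.

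Apply Theorem 1 to $Q$, $Q^c$, and the sets $Q\cap\{g>f_0\}$ and $Q\cap\{g\le f_0\}$ for $g$ in the net. Outside a negligible set, $\mu(\mathbb X)\le3$ and $h$ is within $5\varepsilon$ of some $g$. For this $g$ we get $\int_Q|g-f_0|\le7\varepsilon$. Hence $\int_Q|h-f_0|\le12\varepsilon$ and $\|h-f_0\|_1\le15\varepsilon$, which gives (4).

**Part (C).** Put $\mathcal L(\mu)=e^{-n\mu(\mathbb X)}\prod_ih(Z_i)$ and, for $\varepsilon\in(0,1)$,

$$\mathcal E=\Big\{\mu(\mathbb X)\le2,\ \int_{K^\varepsilon}h<\mathbb P_n(K)-6\varepsilon\Big\}.$$

We map $\mathcal E$ to measures of much larger likelihood, at a bounded cost in prior mass.

Let $\Gamma=\{\sigma<\sigma_0,\ \operatorname{dist}(\xi,K)<\varepsilon/2\}$, with $\sigma_0$ so small that $\int_{K^\varepsilon}k_x\ge1-\varepsilon$ on $\Gamma$. Split $h=h_\Gamma+h_{\Gamma^c}$ accordingly. For $x\notin\Gamma$, the kernels and their gradients are uniformly bounded on $K^{\varepsilon/4}$.

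By the Arzelà–Ascoli theorem, $\{\mu(\mathbb X)\le2\}$ splits into finitely many measurable classes, independent of the data, with the following property. Each class has a continuous function $g\ge0$ on $K$ such that, throughout the class,

$$h_{\Gamma^c}\le g\ \text{ on }K,\qquad\int_Kg\le\int_Kh_{\Gamma^c}+\varepsilon .$$

Fix a class. Extend $g$ plus a small constant to a nonnegative continuous function with compact support and nearly the same integral. Convolve it with a narrow normal density, take a Riemann sum, and multiply by $\varepsilon$. This produces a finite mixture $g_z$ with

$$g_z>\varepsilon g\ \text{ on }K,\qquad\int g_z<\varepsilon\Big(\int_Kg+\varepsilon\Big).$$

Both inequalities persist for $z$ in a product $V=\prod_{j\le l}V_j$ of small neighbourhoods, on which the jumps are bounded below.

Draw $z$ from the normalized restriction of $\nu^{\otimes l}$ to $V$, independently of $\mu$, and put

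$$\mu^*=\mu+\varepsilon\,\mu|_\Gamma+\sum_jv_j\delta_{x_j}.$$

Let $\mu\in\mathcal E$ belong to our class. Then $h^*\ge h$ everywhere and $h^*\ge(1+\varepsilon)h$ on $K$. Since $\mu(\Gamma)\le\int_{K^\varepsilon}h_\Gamma+2\varepsilon$, we also have

$$\mu^*(\mathbb X)-\mu(\mathbb X)\le\varepsilon\Big(\int_{K^\varepsilon}h+4\varepsilon\Big)\le\varepsilon\,(\mathbb P_n(K)-2\varepsilon).$$

Thus $\mu^*(\mathbb X)\le3$. Using $\log(1+\varepsilon)\ge\varepsilon-\varepsilon^2/2$, we get $\mathcal L(\mu^*)\ge e^{n\varepsilon^2}\mathcal L(\mu)$.

When $\mu\sim\Pi$, the law of $\mu^*$ has a bounded $\Pi$-density on $\{\mu(\mathbb X)\le3\}$. Indeed, scaling on $\Gamma$ changes only the gamma variable $\mu(\Gamma)$, and has density

$$(1+\varepsilon)^{-\alpha(\Gamma)}e^{\varepsilon\mu(\Gamma)/(1+\varepsilon)}.$$

This is the simplest case of the quasi-invariance studied by Tsilevich, Vershik and Yor (2001). By the Mecke formula, adding the points $z$ has density at most a constant times $\tilde N(\bigcup V_j)^l$. This is bounded when the total mass is bounded.

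Summing over the classes gives $\int_{\mathcal E}\mathcal L\,d\Pi\le Ce^{-n\varepsilon^2}\int\mathcal L\,d\Pi$. Under $\Pi_n$, the gamma variable $\mu(\mathbb X)$ exceeds $1+\varepsilon$ with exponentially small probability. This proves (5) with $7\varepsilon$ in place of $\varepsilon$.

Finally, let the data be i.i.d. from any $P_0$. The sets $\{P:P(O)>P_0(O)-\epsilon\}$, with $O$ open, generate the weak neighbourhoods of $P_0$. Apply (5) to a compact $K\subset O$ of nearly the same $P_0$-measure, and use $\mathbb P_n(K)\to P_0(K)$. ∎

### 5.6 Proof of Theorem 4

Condition on $\sigma$ and on the partition $\mathcal P$ of the sample induced by $\tilde P$. These are independent under the prior. Let $\bar Z_S$ be the mean of block $S$, and let $\Xi$ be the total within-block sum of squares. Up to a factor $(2\pi)^{-n/2}$, the density of the data is

$$\mathcal L_\sigma=\sigma^{|\mathcal P|-n}e^{-\Xi/(2\sigma^2)}\prod_{S\in\mathcal P}(\sigma^2+|S|)^{-1/2}\exp\Big\{-\frac{\bar Z_S^2}{2(1+\sigma^2/|S|)}\Big\}.$$

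For $\sigma\le s$ and $\sigma'\in[2s,3s]$, there is $c_s>0$, depending only on $s$, such that

$$\frac{\mathcal L_\sigma}{\mathcal L_{\sigma'}}\le(1+9s^2)^{n/2}\Big(\frac{3s}\sigma\Big)^{n-|\mathcal P|}\exp\Big\{-\frac{3\Xi}{8\sigma^2}-c_s\sum_{\{i\}\in\mathcal P}Z_i^2\Big\}.$$

For Cauchy data, with probability tending to one, all spacings exceed $n^{-3}$ and the largest observation exceeds both $0$ and the second largest by $n^{3/4}$. Work on this event.

If $|\mathcal P|<n$, then $\Xi\ge n^{-6}/2$. So for every partition, uniformly in $\sigma\le s$,

$$(3s/\sigma)^{n-|\mathcal P|}\,e^{-3\Xi/(16\sigma^2)}\le e^{O(n\log n)}.$$

Moreover, either the largest observation is a singleton or $\Xi\ge n^{3/2}/2$. In both cases

$$\mathcal L_\sigma/\mathcal L_{\sigma'}\le\exp\{O(n\log n)-cn^{3/2}\},$$

uniformly in $\mathcal P$, $\sigma$ and $\sigma'$. Since $[2s,3s]$ has positive prior mass, the first claim follows by integration.

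The second claim follows from $f\le(2\pi\sigma^2)^{-1/2}$ and $\|f-f_0\|_1=2-2\int f\wedge f_0$. ∎

## 6. Conclusions and future work

(I) For the priors of Theorems 2 and 3, a mismatch between the tails of the prior and of the data does not affect consistency, and neither do singularities of the true density. The proofs give no contraction rate. A quantitative form of Proposition 1, with $\eta$ decreasing in $n$, is a natural route to rates under heavy tails.

(II) Theorem 4 shows that a shared hyperparameter can destroy universal consistency, and it remains to determine which hyperpriors preserve it. We have not treated Pitman–Yor mixtures. We also do not know whether Theorem 3(B) holds for every base measure with full support.
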